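# The IA-automorphism group of the free metabelian group on $n\geq6$ generators is finitely presented

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Phi_n$ be the free metabelian group of rank $n$, and let $IA(\Phi_n)$ be the group of its automorphisms that act trivially on the abelianization. It is known that $IA(\Phi_3)$ is not finitely generated, whereas $IA(\Phi_n)$ is finitely generated for $n\geq4$. We prove that $IA(\Phi_n)$ is finitely presented for every $n\geq6$. Hence, in these ranks, the kernel of the Magnus representation is normally generated in $IA(F_n)$ by finitely many elements, and $Aut(\Phi_n)$ is finitely presented.

**Contents.** 1. Introduction. 2. Background on $IA(\Phi_n)$ and its subgroups. 3. Proof of the main theorem. 4. Lifting elementary elements. 5. The main lemma. 6. Remarks and open problems. 7. Index of notations.

## 1 Introduction

For a group $\Gamma$, let $IA(\Gamma)$ be the kernel of $Aut(\Gamma)\to Aut(\Gamma/\Gamma')$. For the free group $F_n$, Nielsen found a finite presentation of $Aut(F_n)$, and Magnus [Ma] found a finite generating set of $IA(F_n)$. Finite presentability need not pass from the first group to the second, as Krstić and McCool [KM1] showed for $n=3$. Recent results on groups lying between the two are due to Ershov [Er].

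Now let $\Phi_n=F_n/F_n''$. By Bachmuth [Ba], $IA(\Phi_n)$ is a group of matrices over $R=\mathbb Z[x_1^{\pm1},\dots,x_n^{\pm1}]$, and $IA(\Phi_2)$ consists of inner automorphisms. The group $IA(\Phi_3)$ is not finitely generated [BM1]. In higher rank, Bachmuth and Mochizuki [BM2] and Roman'kov [Ro] proved:

**Theorem 1.1.** *For $n\geq4$ the map $Aut(F_n)\to Aut(\Phi_n)$ is onto. In particular, $IA(\Phi_n)$ is finitely generated.*

Whether $Aut(\Phi_n)$ is finitely presented for $n\geq4$ is Problem (M2) in the list of Baumslag, Myasnikov and Shpilrain [BMS]. The same question for $IA(\Phi_n)$ asks for more, since the relations must then form finitely many orbits without the help of $GL_n(\mathbb Z)$. We have found no rank $n\geq4$ in which the literature decides it. Our main result is the following.

**Theorem 1.2.** *For every $n\geq6$, the group $IA(\Phi_n)$ is finitely presented.*

The kernel of $IA(F_n)\to IA(\Phi_n)$ is the kernel of the Magnus representation. Satoh [Sa] proved that its abelianization is not finitely generated. In contrast, Theorems 1.1 and 1.2 give:

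**Corollary 1.3.** *For $n\geq6$, the kernel of the Magnus representation is the normal closure in $IA(F_n)$ of finitely many elements.*

Since finite presentability is preserved by extensions, we also get:

**Corollary 1.4.** *For $n\geq6$, the preimage in $Aut(\Phi_n)$ of any finitely presented subgroup of $GL_n(\mathbb Z)$ is finitely presented. In particular, Problem (M2) has a positive answer for $n\geq6$.*

Our arguments do not decide the ranks $4$ and $5$.

The guiding idea is taken from Ben-Ezra's work [Be] on the congruence subgroup problem for $\Phi_n$, which builds on [BM2]. The group $IA(\Phi_n)$ contains $n$ copies of a congruence subgroup of $GL_{n-1}(R)$. Using these copies and some elementary elements, a matrix can be pushed down the chain of ideals $(x_{u+1}-1,\dots,x_n-1)$, and what remains at each step is measured by $K_1$. We apply this descent to relations instead of elements, so that $K_2$ takes the place of $K_1$.

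The proof takes place in a finitely presented group $H$ that maps onto $IA(\Phi_n)/Inn(\Phi_n)$, and it has three stages.

1. For each $m$, we lift to $H$ the elementary matrices of the $m$-th copy whose entries are divisible by a high power of $x_m-1$, together with their Steinberg relations.
2. We glue these $n$ systems into one conjugation-invariant family of lifted transvections.
3. We show by descent that the family generates a normal subgroup which contains only a polycyclic group of relations, and whose image has polycyclic quotient.

The formulas of §5.1 adapt van der Kallen's construction in [vdK2]. Working with highly divisible entries and then gluing is an idea from the localization methods of Tulenbaev [Tu] and Voronetsky [Vo]. The use of an associativity identity in §4.2 is standard for Steinberg groups, cf. [KM2].

In §2 we fix notations and collect the $K$-theory. In §3 we deduce Theorem 1.2 from a main lemma. The elementary elements are lifted in §4, and the main lemma is proved in §5. Some open problems appear in §6.

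## 2 Background on $IA(\Phi_n)$ and its subgroups

Throughout, $n\geq6$ and $d=n-1$. We write $[g,h]=ghg^{-1}h^{-1}$ and ${}^gh=ghg^{-1}$.

### 2.1 The matrix description

We use the following notations.

- $G=IA(\Phi_n)$, $Inn=Inn(\Phi_n)$ and $\Omega=G/Inn$.
- $\sigma_i=x_i-1$ and $\mathfrak A=(\sigma_1,\dots,\sigma_n)\lhd R$. The subring of $R$ generated by the $x_i^{\pm1}$ with $i\neq p$ is $B_p$.
- $V=R^n$ has basis $e_i$ and dual basis $\varepsilon_i$, and $\sigma=\sum\sigma_ie_i$. Contraction by $v\in V$ is $\iota_v$.
- $M_j$ is the kernel of $\iota_\sigma$ on $\Lambda^jV^*$, and $M=M_1$.
- $k_{ij}=\iota_\sigma(\varepsilon_i\wedge\varepsilon_j)=\sigma_i\varepsilon_j-\sigma_j\varepsilon_i$, and similarly $k_{ijl}\in M_2$ and $k_{ijlr}\in M_3$.
- $M^{(p)}$ is the $B_p$-span of the $k_{ij}$ with $i,j\neq p$.

The Koszul complex is exact, so $M$ is generated by the $k_{ij}$, subject to the Koszul relations. For $\varphi\in M_j$ and any $m$,
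$$\sigma_m\varphi=\iota_\sigma(\varepsilon_m\wedge\varphi).\tag{2.1}$$

The Fox derivative $\partial:\Phi_n\to V^*$ is given by $\partial x_i=\varepsilon_i$ and $\partial(gh)=\partial g+\bar g\,\partial h$, where $\bar g\in\mathbb Z^n$ is the class of $g$. By the Magnus embedding, $\partial$ identifies $\Phi_n'$ with $M$, and $\partial[x_i,x_j]=k_{ij}$. The group $Aut(\Phi_n)$ acts semilinearly on $V^*$ by $\alpha(\partial g)=\partial(\alpha g)$, and so also on $V$ and $\Lambda^jV^*$. This action identifies $G$ with the stabilizer of $\sigma$ in $GL(V)$, and all elements of $G$ are congruent to $1$ modulo $\mathfrak A$ (see [Ba], [Be, §2]). For an ideal $J$, let $G(J)$ consist of the elements congruent to $1$ modulo $J$.

For $b\in M$ and $v\in V$ with $bv=0$, put $T(v,b)=1+vb\in G$. The inner automorphism $inn(h)$ acts by
$$c\mapsto\bar hc-(c\sigma)\partial h\quad(c\in V^*),\qquad v\mapsto\bar h^{-1}\big(v+(\partial h\,v)\sigma\big)\quad(v\in V).\tag{2.2}$$
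In particular $T(\sigma,b)$ is inner, so the image of $T(v,b)$ in $\Omega$ depends only on $b$ and on $v$ modulo $R\sigma$.

By [Ma] and Theorem 1.1, $G$ is generated by the *Magnus generators*
$$C_{pl}:x_p\mapsto x_l^{-1}x_px_l,\qquad L_{pij}=T(e_p,k_{ij}):x_p\mapsto[x_i,x_j]^{-1}x_p.$$
Here the indices are distinct and the other letters are fixed. We write $\mathbb F_n$ for the free group on these generators.

Fix $u$. Let $P_u\leq G$ be the stabilizer of $x_u$, and let $V_u=\ker\varepsilon_u\cong R^d$. Restriction embeds $P_u$ in $GL(V_u)$. The image contains the congruence subgroup $GL_d(R,\sigma_u)$, because $1+\sigma_u(c_{pq})$ is the restriction of $1+\sum c_{pq}e_pk_{uq}$. This is the subgroup $IGL_{n-1,u}$ of [Be].

Let $\Phi^{(u)}\leq P_u$ be the group of inner automorphisms of $\langle x_p:p\neq u\rangle\cong\Phi_{n-1}$, extended so as to fix $x_u$. Put
$$Q_u=GL_d(R,\sigma_u)\rtimes\Phi^{(u)}\leq P_u.$$
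The projection to $\Phi^{(u)}$ is given by setting $x_u=1$. The commutator subgroup of $\Phi^{(u)}$ is $M^{(u)}$, where $b$ corresponds to $T(\sigma-\sigma_ue_u,b)$. Hence
$$b\in M^{(u)}\leq\Phi^{(u)}\ \text{ and }\ T(e_u,-\sigma_ub)\ \text{ have the same image in }\Omega.\tag{2.3}$$

Let $J_u=(\sigma_{u+1},\dots,\sigma_n)$, so that $J_0=\mathfrak A$ and $J_n=0$. Part (b) of the next lemma is our form of the descent in [BM2] and [Be].

**Lemma 2.1.** *Let $1\leq u\leq n$.*

*(a) If $J=0$ or $J=J_u$, then $P_u\cap(G(J)\,Inn)=(P_u\cap G(J))\times\langle inn(x_u)\rangle$.*

*(b) $G(J_{u-1})\cap G(\mathfrak A^2)\subseteq Q_u\,G(J_u)\,Inn$.*

*Proof.* (a) If $inn(h)$ fixes $\varepsilon_u$ modulo $J$, then $\sigma_u\partial h\equiv(\bar h-1)\varepsilon_u$ by (2.2). Since $R/J$ is a Laurent ring in which $\sigma_u\neq0$, we get $\bar h\equiv x_u^j$ and $\partial h\equiv\partial(x_u^j)$ for some $j$. So $inn(h)\equiv inn(x_u)^j$. Also, $inn(x_u)$ acts on $V_u$ as the scalar $x_u^{-1}$, so the product is direct.

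(b) Let $g$ belong to the left side, and work modulo $J_u$. Then $\varepsilon_ug\equiv\varepsilon_u+\sigma_ub$, where $b\sigma\equiv0$ and the entries of $b$ lie in $\mathfrak A$. Such a row is congruent to a combination of the $k_{ij}$: use Koszul exactness for its first $u$ entries, and $k_{ip}\equiv\sigma_i\varepsilon_p$ for $i\leq u<p$. So we may take $b\in M$.

The element $g_1=gT(\sigma,-b)$ fixes $\varepsilon_u$ modulo $J_u$. Let $b'\in M^{(u)}$ be obtained from $b$ by setting $x_u=1$ and deleting the $u$-th entry. Modulo $J_u$, the element $g_1T(\sigma-\sigma_ue_u,b')$ restricts on $V_u$ to an element of $GL_d(R/J_u,\sigma_u)$. Since $R/J_u$ is a subring of $R$, this restriction comes from $GL_d(R,\sigma_u)$. A matrix over $R/J_u$ that fixes $\sigma$ and $\varepsilon_u$ is determined by its restriction. Hence $g_1\in Q_uG(J_u)$. ∎

By (a), $SL_d(R,\sigma_u)$ embeds in $\Omega$.

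### 2.2 Results from $K$-theory

All rings are commutative. Let $K_2(d,A)$ be the kernel of $St_d(A)\to E_d(A)$. As usual, $E_d(A,J)$ is the normal closure in $E_d(A)$ of the elementary matrices with off-diagonal entry in $J$. Recalling that $d\geq5$, we use the following facts.

- **(K1)** If $A$ is a Laurent ring over $\mathbb Z$, then $SL_d(A)=E_d(A)$, and this group is transitive on unimodular columns [Su]. For any $A$, the group $E_d(A,J)$ is normal in $GL_d(A)$ and contains $[GL_d(A,J),E_d(A)]$ ([Su], [Va]).
- **(K2)** $K_2(d,A)$ is central in $St_d(A)$ [vdK2]. It embeds in $K_2(A)$ if $A$ is Noetherian and $d\geq\dim A+3$ [vdK1].
- **(K3)** Let $A$ be a domain. If $a,b\in A$ are comaximal, an element of $K_2(d,A_a)$ that dies over $A_{ab}$ comes from an element of $K_2(d,A)$ that dies over $A_b$. If $f$ is monic, then $K_2(d,A[x])\to K_2(d,A[x]_f)$ is injective. See [Tu, Proposition 1.4, Corollary 5.2] and [LSV, §2].
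- **(K4)** If $A$ is a finitely generated ring, then $St_d(A)$ is finitely presented ([RS], [KM2]).

**Proposition 2.2.** *If $A$ is a Laurent ring over $\mathbb Z$ in finitely many variables, then $SL_d(A)$ is finitely presented.*

*Proof.* The group $K_2(A)$ is finitely generated, by the fundamental theorem of $K$-theory. By (K1) and (K4), it suffices to show that $K_2(d,A)\to K_2(A)$ is injective. This is a case of a theorem of Bhaumik [Bh, Theorem 1.2]; we recall how it follows from the facts above.

We allow $A=A_0[x_1^{\pm1},\dots,x_k^{\pm1}]$ with $A_0$ any Noetherian domain of dimension at most $1$, and use induction on $k$. The case $k=0$ is (K2). Let $S$ be the set of monic $f\in A_0[x_k]$ with $f(0)=1$. A prime of height $2$ in $A_0[x_k^{\pm1}]$ lies over a maximal ideal of $A_0$, and therefore meets $S$. So $S^{-1}A_0[x_k^{\pm1}]$ has dimension at most $1$.

By induction, an element of the kernel dies over $A_f$ for some $f\in S$. As $f$ and $x_k$ are comaximal, it comes from an element over $A_0[x_1^{\pm1},\dots,x_{k-1}^{\pm1}][x_k]$ that dies after inverting $f$. That element is trivial by (K3). ∎

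For an ideal $J\lhd A$, let $\mathcal T(A,J)$ be the group with generators $\{v,\beta\}$, where $v\in E_d(A)e_1$ and $\beta$ is a row over $J$ with $\beta v=0$, and with the relations

- **(T1)** $\{v,\beta\}\{v,\beta'\}=\{v,\beta+\beta'\}$;
- **(T2)** ${}^{\{v,\beta\}}\{v',\beta'\}=\{gv',\beta'g^{-1}\}$, where $g=1+v\beta$;
- **(T3)** $\{av+v',\beta\}=\{v,a\beta\}\{v',\beta\}$, where $a\in A$, $(v,v')\in E_d(A)(e_1,e_2)$ and $\beta v=\beta v'=0$.

It maps onto $E_d(A,J)$ by $\{v,\beta\}\mapsto1+v\beta$, and $E_d(A)$ acts on it by $g\{v,\beta\}=\{gv,\beta g^{-1}\}$. We need one more fact.

- **(K5)** If $A\to A/J$ splits, then $\mathcal T(A,J)$ is the kernel of $St_d(A)\to St_d(A/J)$, and the action above is conjugation ([Tu], [LS, Proposition 3.2]).

**Proposition 2.3.** *Let $J=\sigma_u\mathfrak c$, where the ideal $\mathfrak c\lhd R$ contains a power of $\mathfrak A$. Then:*

*(a) $GL_d(R,\sigma_u)/E_d(R,J)$ is polycyclic.*

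*(b) The kernel $C$ of $\mathcal T(R,J)\to E_d(R,J)$ is finitely generated.*

*Proof.* Put $\Gamma=SL_d(R)$, $\Gamma_0=SL_d(B_u)$, $E=E_d(R,J)$ and $\mathcal T=\mathcal T(R,J)$.

(a) Determinants in $GL_d(R,\sigma_u)$ are powers of $x_u$, so it suffices to treat $\Pi=SL_d(R,\sigma_u)/E$. The ideal $\sigma_uR/J$ is nilpotent and has finitely generated additive group. So $\Pi_1=SL_d(R,\sigma_u)/SL_d(R,J)$ is finitely generated and nilpotent, and $\Pi_1\rtimes\Gamma_0$ is finitely presented. By (K1), the finitely generated group $\Gamma/E=\Pi\rtimes\Gamma_0$ is a central extension of it. The kernel of this extension is therefore finitely generated.

(b) By (T2), $\mathcal T\to\Gamma$ is a crossed module. It satisfies $[\mathcal T,\Gamma]=\mathcal T$, because the $\Gamma$-translates of the elements
$$\{e_1,a\varepsilon_2\}=\{e_1+e_3,a\varepsilon_2\}\{e_3,a\varepsilon_2\}^{-1}$$
generate $\mathcal T$.

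We claim that $\Gamma$ acts trivially on $C$. Let $D=\{(a,a')\in R\times R:a\equiv a'\bmod J\}$. The first projection splits, with kernel $0\times J$. The second projection induces a $\Gamma$-equivariant surjection $\mathcal T(D,0\times J)\to\mathcal T$. By (K5), the preimage of $C$ lies in $K_2(d,D)$, which is central. This proves the claim.

Consequently, commutators define a surjection onto $\mathcal T$ from the nonabelian exterior product $E\wedge\Gamma$. So $C$ is a quotient of $\mathcal M=\ker(E\wedge\Gamma\to E)$. By [BL] (see also [El]), there is an exact sequence
$$H_3(\Gamma)\to H_3(\Gamma/E)\to\mathcal M\to H_2(\Gamma).$$
The last group is finitely generated by Proposition 2.2. The image of the first map contains the summand $H_3(\Gamma_0)$. The quotient of $H_3(\Pi\rtimes\Gamma_0)$ by this summand is filtered by subquotients of the groups $H_p(\Gamma_0,H_{3-p}(\Pi))$ with $p\leq2$. These are finitely generated, since $\Gamma_0$ is finitely presented and $\Pi$ is polycyclic. Hence $\mathcal M$ is finitely generated. ∎

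### 2.3 Approximations

An *approximation* is a finitely presented quotient $H$ of $\mathbb F_n$ through which $\mathbb F_n\to\Omega$ factors. An element of $H$ *lifts* $g\in G$ if the two have the same image in $\Omega$.

A statement holds *eventually* if it holds after $H$ is replaced by a quotient approximation. Such a statement may concern infinitely many elements, but we replace $H$ only finitely many times. Two facts are immediate:

- A homomorphism from a finitely presented group to $\Omega$ eventually lifts to $H$.
- Two homomorphisms from a finitely generated group to $H$ that agree in $\Omega$ eventually agree.

In particular, conjugation by $\alpha\in Aut(\Phi_n)$ on $\Omega$ lifts to a homomorphism $\alpha_*$ from $H$ to another approximation. For given $\alpha$ and $\beta$, eventually $(\alpha\beta)_*=\alpha_*\beta_*$. If $\alpha\in G$, then $\alpha_*$ is eventually conjugation by a given lift of $\alpha$.

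## 3 Proof of the main theorem

The following main lemma is proved in §5.

**Lemma 3.1.** *There are an approximation $H$, an integer $N\geq1$, and elements $X(v,\omega)\in H$ with the properties below. They are defined for $v\in V$ and $\omega\in I\Lambda^3V^*$, where $I=(\sigma_1^N,\dots,\sigma_n^N)$. Put $I'=(\sigma_1^{3N},\dots,\sigma_n^{3N})$, and for an ideal $J$ put*
$$W(J)=\langle X(v,\omega):v\in V,\ \omega\in JI\Lambda^3V^*\rangle.$$

1. *$X(v,\omega)$ lifts $T(v,\iota_v\iota_\sigma\omega)$ and is additive in $\omega$. If $h$ lifts $g\in G$, then ${}^hX(v,\omega)=X(gv,g\omega)$. In particular, $W(J)$ is normal.*
2. *If $v\equiv v'\bmod J$ and $\omega\in I'\Lambda^3V^*$, then $X(v,\omega)\equiv X(v',\omega)\bmod W(J)$.*
3. *For each $u$ there is a subgroup $\tilde Q_u\leq H$ that contains $W(\sigma_uR)$ and maps injectively into the image of $Q_u$ in $\Omega$.*
4. *For each $u$ there is a homomorphism $\theta_u:E_d(R,\sigma_uI)\to\tilde Q_u$, lifting the inclusion in $G$, such that*
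$$\theta_u(1+\sigma_uv\,\iota_v\eta)=X(v,\varepsilon_u\wedge\eta)$$
*for all unimodular $v\in V_u$ and all $\eta\in I\Lambda^2V_u^*$.*

Here $V_u^*$ is identified with the span of the $\varepsilon_p$, $p\neq u$. For any ideal $\mathfrak c$, the matrices $1+\sigma_uv\,\iota_v\eta$ with $\eta\in\mathfrak c\Lambda^2V_u^*$ generate $E_d(R,\sigma_u\mathfrak c)$. Indeed, if $\ell v=1$ and $\beta v=0$, then $\beta=\iota_v(\ell\wedge\beta)$. Also, by (2.3),
$$X(e_u,\sigma_ua\,\varepsilon_u\wedge\varepsilon_i\wedge\varepsilon_j)\ \text{ lifts }\ ak_{ij}\in M^{(u)}\leq Q_u\qquad(a\in I\cap B_u).\tag{3.1}$$

Let $K=\ker(H\to\Omega)$ and $W=W(\mathfrak A)$, and let $\bar W$ be the image of $W$ in $\Omega$.

**Proposition 3.2.** *$\Omega/\bar W$ is polycyclic.*

*Proof.* Let $L\lhd G$ be the preimage of $\bar W$. By Lemma 3.1(4) and (3.1), $L$ contains $E_d(R,\sigma_u\mathfrak AI)$ and $(I\cap B_u)M^{(u)}$. So $Q_u/(Q_u\cap L)$ is polycyclic, by Proposition 2.3(a). The group $G/G(\mathfrak A^2)$ is finitely generated abelian. By Lemma 2.1(b), each quotient $G(J_{u-1})L/G(J_u)L$ is therefore polycyclic. These quotients form a normal series of $G/L$. ∎

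**Proposition 3.3.** *$K\cap W$ is polycyclic.*

*Proof.* Fix $u$ and put $J=J_u$. It suffices to show that $(K\cap W(J_{u-1}))/(K\cap W(J))$ is polycyclic.

Let $D$ consist of the elements of $\tilde Q_u$ that lift elements of $G(J)$, and let $Z=D\cap W(J)$. We have $W(J_{u-1})=W(\sigma_uR)W(J)$. If $qw\in K$ with $q\in W(\sigma_uR)$ and $w\in W(J)$, then $q\in D$. So the quotient in question embeds in $D/Z$.

By Lemmas 3.1(3) and 2.1(a), we may regard $D$ as a subgroup of $Q_u\cap G(J)$. We examine the two factors of $Q_u$ separately.

*The factor $\Phi^{(u)}$.* Put $B=B_u$. By (3.1), the projection of $Z$ contains $(J\cap B)(I\cap B)M^{(u)}$. The projection of $D$ meets $M^{(u)}$ inside the $B$-module
$$M_J=\{b\in M^{(u)}:(\sigma-\sigma_ue_u)b\equiv0\bmod J\}.$$
For $p\neq u$ we have $\sigma_pM_J\subseteq(J\cap B)M^{(u)}$. If $u=1$, this holds because $\sigma_p\in J$. If $u>1$, then every $b\in M_J$ has its entries in $J$, and $\sigma_pb=\sum_qb_qk_{pq}$.

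Thus $M_J/(J\cap B)(I\cap B)M^{(u)}$ is a finitely generated $B$-module killed by a power of $\mathfrak A\cap B$. It is therefore a finitely generated abelian group. Hence the projection of $D$ is polycyclic modulo that of $Z$.

*The factor $GL_d(R,\sigma_u)$.* Let $\rho:R\to R$ send $x_{u+1},\dots,x_n$ to $1$ and fix the other variables. It preserves $I'$, and $a-\rho a\in JI$ for $a\in I'$. By Lemma 3.1(1) and (2),
$$\theta_u(g)\equiv\theta_u(\rho g)\bmod W(J)$$
for the generators $g=1+\sigma_uv\,\iota_v\eta$ of $E_d(R,\sigma_uI')$. Hence this holds for all $g$ in that group. If $g\in G(J)$, then $\rho g=1$.

So $Z$ contains $E_d(R,\sigma_uI')\cap G(J)$. By Proposition 2.3(a), $D\cap GL_d(R,\sigma_u)$ is polycyclic modulo its intersection with $Z$. ∎

*Proof of Theorem 1.2.* The finitely generated group $H/W$ maps onto the polycyclic group $\Omega/\bar W$. So the kernel $KW/W$ is finitely normally generated. By Proposition 3.3, $K$ is then finitely normally generated in $H$, and $\Omega$ is finitely presented.

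By Proposition 4.2 below, $\Phi_n\rtimes\mathbb F_n$ is finitely presented. It maps onto $G$, with $\Phi_n$ mapping isomorphically onto $Inn$. The kernel projects isomorphically onto $\ker(\mathbb F_n\to\Omega)$, so it too is finitely normally generated. ∎

## 4 Lifting elementary elements

We treat first the elements $T(e_p,b)$ in which $b$ does not involve $x_p$, and then allow general coefficients.

### 4.1 Elements of type 1

In the next two statements $k\geq5$. Let $\mathcal S\leq\mathbb F_k$ be generated by the Magnus generators that fix $x_1$ and $x_2$.

**Lemma 4.1.** *An $\mathcal S$-invariant subgroup $C\leq F_k$ that contains all $[x_i,x_j^{\pm1}]$ contains $F_k'$.*

*Proof.* Let $z\in\{x_3,\dots,x_k\}$, and let $A_z$ be generated by the other letters. For $\gamma\in A_z'$, the automorphism $h_\gamma:z\mapsto\gamma z$ comes from $\mathcal S$. If $y$ is a letter of $A_z$ or the inverse of one, then
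$$h_\gamma[z,y]=\gamma\cdot[z,y]\cdot{}^y\gamma^{-1}.$$
So $C\cap A_z'$ is normal in $A_z$, and hence $A_z'\subseteq C$.

Let $\Xi$ be the group of $\gamma\in A_z'$ with ${}^{z^a}\gamma\in C$ for all $a\in\mathbb Z$. It contains the commutators $[x_p,x_q]$ of letters of $A_z$. Indeed, if $p,q\geq3$, then ${}^{z^a}[x_p,x_q]$ is an $\mathcal S$-image of $[x_p,x_q]$, and otherwise it omits one of $x_3,\dots,x_k$. The element ${}^{z^a}[z,y]$ also omits one of these letters, so it lies in $C$.

Apply $h_\gamma$ to this last element, with $\gamma\in\Xi$. Since $(\gamma z)^a\in Cz^a$, we get ${}^{z^a}(\gamma\cdot[z,y]\cdot{}^y\gamma^{-1})\in C$. So ${}^y\gamma\in\Xi$, and therefore $\Xi=A_z'$.

Now take $z=x_3$. The group $F_k'$ is generated by $A_z'$ and the elements $[z^a,w]$ with $w\in A_z$. Write $w=\gamma x_4^bw'$, where $\gamma\in A_z'$ and $w'$ omits $x_3$ and $x_4$. Then
$$[z^a,w]=[z^a,\gamma]\cdot{}^\gamma\big([z^a,x_4^b]\cdot{}^{x_4^b}[z^a,w']\big),$$
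and each factor has been shown to lie in $C$. ∎

**Proposition 4.2.** *The groups $\Phi_k\rtimes\mathbb F_k$ and $(\Phi_k'\rtimes\Phi_k)\rtimes\mathbb F_k$ are finitely presented.*

*Proof.* In $F_k\rtimes\mathbb F_k$, impose that each $[x_i,x_j]$ commutes with each $[x_p,x_q^{\pm1}]$. The centralizer of $[x_1,x_2]$ is then $\mathcal S$-invariant, so it contains $F_k'$ by Lemma 4.1. The same holds for every $[x_i,x_j]$. Thus $F_k'$ becomes abelian, and we have presented the first group.

For the second group, adjoin generators $b_{ij}=b_{ji}^{-1}$, standing for the elements $k_{ij}$ of the new copy of $\Phi_k'$. Impose that $b_{ij}$ commutes with all $b_{pq}$, with all $[x_p,x_q^{\pm1}]\in\Phi_k$, and with the Magnus generators fixing $x_i$ and $x_j$. By Lemma 4.1, the conjugate of $b_{ij}$ by $g\in\Phi_k$ now depends only on $\mu=\bar g$. Call it $b_{ij}(\mu)$, and let $\mathcal B$ be the group generated by these elements.

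Impose the Koszul relations. For each Magnus generator $h$, impose relations expressing the conjugates of $b_{ij}$ by $h^{\pm1}$ as elements of $\mathcal B$. Since $h$ acts trivially on $\mathbb Z^k$, a formula for ${}^hb_{ij}$ gives the formula for ${}^hb_{ij}(\mu)$ by shifting by $\mu$. So $\mathcal B$ is normal. Impose also the following finitely many true relations:

(i) ${}^hb_{ij}=b_{ij}(x_l)$, where $h$ conjugates $x_i$ and $x_j$ by $x_l$. For $l=i$ this word moves only $x_j$.

(ii) ${}^hb_{zy}=b_{pq}\,b_{zy}\,b_{pq}(x_y)^{-1}$, where $h=L_{zpq}^{-1}$ and $z\notin\{p,q,y\}$.

Call $(\mu;ij)$ *good* if $b_{ij}(\mu)$ commutes with $b_{12}$. All $(1;ij)$ are good, and the centralizer of $b_{12}$ is $\mathcal S$-invariant.

By (i), $(\mu;ij)$ is always good when $i,j\geq3$. Also by (i), for $j\geq3$ the goodness of $(\mu;1j)$ does not depend on the exponent of $x_1$, and that of $(\mu;2j)$ does not depend on the exponent of $x_2$.

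By (ii), if $z\geq3$, $z\notin\{p,q\}$ and $(\mu;zy)$ is good, then $(\mu;pq)$ is good exactly when $(\mu x_y;pq)$ is. We use this three times.

- Taking $y\geq3$ shows that goodness does not depend on the exponents of $x_3,\dots,x_k$.
- Taking $y=2$ and $\mu\in\langle x_2\rangle$ shows that every $(x_2^a;1j)$ with $j\geq3$ is good. Hence all $(\mu;1j)$ are good, and symmetrically all $(\mu;2j)$.
- Taking $y=1,2$ now shows that all $(\mu;12)$ are good.

So $b_{12}$ is central in $\mathcal B$, and likewise so is every $b_{ij}$. Thus $\mathcal B$ is abelian, and the Koszul relations identify it with $\Phi_k'$. ∎

Let $O_p\leq H$ be generated by the Magnus generators in which the index $p$ does not occur.

**Corollary 4.3.** *Eventually there are homomorphisms $\xi_p:M^{(p)}\to H$ such that $\xi_p(b)$ lifts $T(e_p,b)$, and:*

*(a) $\xi_p(k_{ij})=L_{pij}$ and ${}^{C_{pl}}\xi_p(b)=\xi_p(x_lb)$.*

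*(b) ${}^h\xi_p(b)=\xi_p(hb)$ when $h$ is a word in the generators of $O_p$.*

*(c) $\xi_q(ak_{ij})\in O_p$ if $p\notin\{q,i,j\}$ and $a\in B_p\cap B_q$.*

*(d) If $\alpha$ is an automorphism of $\langle x_q:q\neq p\rangle$, extended to fix $x_p$, then eventually $\alpha_*\xi_p(b)=\xi_p(\alpha b)$ for all $b$. Permutations of the letters eventually permute the maps $\xi_p$ in the natural way.*

*Proof.* Map $(\Phi_d'\rtimes\Phi_d)\rtimes\mathbb F_d$ to $G$ by $b\mapsto T(e_p,b)$ and $x_l\mapsto C_{pl}$, and by the inclusion of Magnus generators. Proposition 4.2 allows us to lift this map to $H$. This gives (a) and (b), and (c) follows from (a).

For (d), impose the equality for $b=k_{ij}$. Impose also that $\alpha_*C_{pl}$ is the appropriate word in the $C_{pl'}$. Then use (a). Permutations are treated in the same way. ∎

### 4.2 Elements of type 2

Fix $m$ and put $t=\sigma_m$. Unless stated otherwise, the indices in this subsection differ from $m$, so at least five are available. For $a\in tB_p$ put
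$$\xi_{pq}(a)=\xi_p(t^{-1}a\,k_{mq}).$$
It lifts the elementary matrix $1+aE_{pq}$ of $GL_d(R,t)\leq P_m$.

We will use the following identity. If $[f,h]=1$, and $[g,h]$ commutes with $h$ and with $[f,g]$, then
$$[f,[g,h]]=[[f,g],h].\tag{4.1}$$
Indeed, ${}^f[g,h]=[[f,g]g,h]=[g,h]\,[[f,g],h]$.

**Proposition 4.4.** *There are homomorphisms $z_{pq}:t^6R\to H$ that agree with $\xi_{pq}$ on $t^6B_p$, such that $z_{pq}(a)$ lifts $1+aE_{pq}$ and*
$$[z_{pq}(a),z_{rs}(b)]=1\quad(q\neq r,\ s\neq p),\qquad[z_{pq}(a),z_{qs}(b)]=z_{ps}(ab)\quad(s\neq p).$$

*Proof.* By Corollary 4.3(b) and (c), for distinct $p,q,s$,
$$[\xi_{pq}(a),\xi_{qs}(b)]=\xi_{ps}(ab)\quad\text{if }b\in B_p\cap B_q.\tag{4.2}$$

*Step 1: $\xi_{pq}(a)$ commutes with $\xi_{rs}(b)$ if $q\neq r$, $s\neq p$ and $t^2\mid a$.* This is clear if $p=r$. Otherwise choose $l\notin\{p,q,r,s\}$, and let $a/t^2$ and $b/t$ be monomials. Conjugation by $C_{pl}$ multiplies $a$ by $x_l$ and fixes $\xi_{rs}(b)$, and the symmetric statement holds for $C_{rl}$. So we may assume $a,b\in B_l$.

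Then $\xi_{pq}(a)=[\xi_{pl}(t),\xi_{lq}(a/t)]$. Since $\xi_{pl}(t)\in O_r$ and $\xi_{rs}(b)\in O_l$, Corollary 4.3(b) shows that $\xi_{rs}(b)$ commutes with both entries of this commutator.

*Step 2: the definition.* From now on, all arguments of the $\xi_{pq}$ are divisible by $t^2$. For distinct $p,l,j,q$, Step 1, (4.1) and (4.2) give
$$[\xi_{pl}(a),\xi_{lq}(cb)]=[\xi_{pj}(ac),\xi_{jq}(b)]\qquad(c\in t^2(B_p\cap B_l),\ b\in t^2(B_l\cap B_j)).\tag{4.3}$$
Take $c=t^2$ and $b=t^2x_p^e$. Since there are three indices other than $p$ and $q$, it follows that
$$z_{pq}(at^2x_p^e):=[\xi_{pj}(a),\xi_{jq}(t^2x_p^e)]\qquad(a\in t^4B_p)$$
does not depend on $j$.

Let $r\neq q$ and $s\neq p$. Choosing $j\notin\{r,s\}$ shows that this element commutes with the values of $\xi_{rs}$. Expanding the elements $z_{rs}$ through an index outside $\{p,q\}$ then shows that it commutes with them as well. It is therefore additive in $a$, and it extends additively to $t^6R=\bigoplus_et^6x_p^eB_p$. By (4.2) it agrees with $\xi_{pq}$ on $t^6B_p$.

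Let $\Xi_{pq}$ be generated by the values of $\xi_{pq}$ and $z_{pq}$. These groups commute as in the first Steinberg relation. So (4.1) applies to $f\in\Xi_{pl}$, $g\in\Xi_{lj}$ and $h\in\Xi_{jq}$ whenever $[f,g]\in\Xi_{pj}$ and $[g,h]\in\Xi_{lq}$. Commutators that lie in these groups are additive in each argument. In particular, (4.3) gives
$$[\xi_{pl}(t^2B_p),\xi_{lq}(t^4B_l)]\subseteq z_{pq}(t^6R).\tag{4.4}$$

*Step 3: the second relation.* Fix $p$. For $l,q\neq p$, call $h\in\Xi_{lq}$ *good* if $[z_{pl}(t^6R),h]\subseteq z_{pq}(t^6R)$. The good elements of $\Xi_{lq}$ form a subgroup. By (4.1), if $g\in\Xi_{lj}$ and $h\in\Xi_{jq}$ are good and $[g,h]\in\Xi_{lq}$, then $[g,h]$ is good.

The element $\xi_{lq}(b)$ is good if $b\in B_j$ for some $j\notin\{p,l,q\}$. To see this, expand $z_{pl}$ through $j$ and apply (4.1), (4.2) and (4.4).

Now let $j\notin\{p,l,q\}$. Write a monomial of $B_l$ as $x_j^e\mu$ with $\mu\in B_l\cap B_j$. Then
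$$\xi_{lq}(t^4x_j^e\mu)=[\xi_{lj}(t^2x_j^e),\xi_{jq}(t^2\mu)]$$
is a commutator of good elements. Hence all of $\xi_{lq}(t^4B_l)$ is good. The formula that defines $z_{lq}$ now shows that all of $z_{lq}(t^6R)$ is good. Since $z_{pq}(t^6R)$ embeds in $\Omega$, the commutators have the stated values. ∎

For a row $\beta\in t^6V_m^*$ with $\beta_r=0$ and a column $w\in t^6V_m$ with $w_r=0$, put
$$z_r(\beta)=\prod_qz_{rq}(\beta_q),\qquad z^r(w)=\prod_pz_{pr}(w_p).$$
By Proposition 4.4, a word in the $z_{pq}$ with $p,q\neq r$ conjugates these elements as its matrix does.

**Proposition 4.5.** *Let $\alpha$ be $x_p\mapsto x_p^{-1}$ or $x_p\mapsto x_qx_p$, where $q=m$ is allowed, and let $r\notin\{p,q\}$. Eventually $\alpha_*z_r(\beta)=z_r(\alpha\beta)$ and $\alpha_*z^r(w)=z^r(\alpha w)$ for all $\beta$ and $w$ divisible by $t^{24}$.*

*Proof.* Each row subgroup and each column subgroup embeds in $\Omega$. So it suffices to show that the images lie in the correct subgroup.

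Let $i\notin\{p,q\}$, and let $\mu$ be a monomial. Choose $l\notin\{p,q,i,j\}$ and write
$$z_{ij}(t^{12}\mu)=[\xi_{il}(t^6\mu_1),\xi_{lj}(t^6\mu_2)].$$
By Corollary 4.3(d), $\alpha_*$ takes the first entry into $z_{il}(t^6R)$. It takes the second to a product of elements $z_{lj'}$ with $j'\in\{j,p,q\}$. So the image lies in the $i$-th row subgroup, and $\alpha_*$ acts correctly on that row.

It remains to treat $z_{ir}$ for $i\in\{p,q\}$. Choose $l\notin\{p,q,r\}$, and impose the relation $\alpha_*z_{il}(t^{12})=z^l(t^{12}\alpha e_i)$. The vector $\alpha e_i$ is supported on $\{p,q\}$. So the image of $z_{ir}(t^{24}a)=[z_{il}(t^{12}),z_{lr}(t^{12}a)]$ lies in the $r$-th column subgroup. ∎

## 5 The main lemma

We call the system of §4.2 *chart $m$*. An element of $M_j$ is *$m$-deep* if it is divisible by a sufficiently high power of $\sigma_m$. The required power is raised finitely many times below, and it never depends on the vectors involved.

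In §5.1 we lift transvections within one chart. In §5.2 we compare the charts and glue them. In §5.3 we construct $\theta_u$ and $\tilde Q_u$.

### 5.1 Transvections in one chart

Call $b\in M$ *sparse* if it vanishes at two or more indices other than $m$.

**Proposition 5.1.** *For $v\in V$ and $m$-deep sparse $b\in M$ with $bv=0$, there are lifts $Y(v,b)=Y_m(v,b)$ of $T(v,b)$ with the following properties.*

- **(Y1)** *$Y(v+v',b)=Y(v,b)Y(v',b)$ and $Y(av+a'\sigma,b)=Y(v,ab)$.*
- **(Y2)** *If $b_1,\dots,b_k$ vanish at a common index other than $m$, then the $Y(v,b_i)$ commute. Their product is $Y(v,\sum b_i)$ whenever the sum is sparse.*
- **(Y3)** *If $r\neq m$ and $b_r=0$, then $Y(e_r,b)=z_r(b|_{V_m})$. For $b\in M^{(r)}$ this equals $\xi_r(b)$.*
- **(Y4)** *$[Y(v,c),Y(e_r,b)]=Y(v,c_rb)$ if $r\neq m$, $bv=0$, and $b,c$ have a common zero $s\notin\{m,r\}$.*
- **(Y5)** *For $\alpha$ and $r$ as in Proposition 4.5, eventually $\alpha_*Y(v,b)=Y(\alpha v,\alpha b)$ whenever $b_r=0$ and $\alpha b$ is sparse.*

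*Proof.* Put $\tau=t^{24}$. For $w\in V_m$ and $\beta\in V_m^*$ with $\beta w=0$ and $\beta_r=0$, let $w^r=w-w_re_r$ and
$$U_r(w,\beta)=[z^r(\tau w^r),z_r(\tau\beta)]\cdot z_r(\tau^2w_r\beta).\tag{5.1}$$
This lifts $1+\tau^2w\beta$. We first claim that
$$U_r(w,c\beta)=U_s(cw,\beta)\quad\text{if }r\neq s,\ \beta_r=\beta_s=0,\ c\in\tau R.\tag{5.2}$$

Write $w=w_0+w_re_r+w_se_s$. Apply (4.1) to $z^r(\tau w_0)$, $z_{rs}(c)$ and $z_s(\tau\beta)$. This gives
$$Z:=[z^r(\tau w_0),z_r(\tau c\beta)]=[z^s(\tau cw_0),z_s(\tau\beta)].$$
Expanding (5.1), each side of (5.2) is a product of $Z$, $z_r(\tau^2cw_r\beta)$ and $z_s(\tau^2cw_s\beta)$. The last two elements commute with each other. The second expression for $Z$ shows that $Z$ commutes with the first of them, and the first expression shows that it commutes with the other. This proves (5.2).

Now let $\beta\in\tau^2V_m^*$ vanish at $r$ and $s$, and write $\beta=\tau^2\beta_0$. Then
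$$U_r(w,\beta)=U_s(\tau w,\tau\beta_0)=U_r(\tau^2w,\beta_0)=U_s(w,\beta).$$
Also $U_r(aw,\beta)=U_s(\tau^2aw,\beta_0)=U_r(w,a\beta)$.

The commutator in (5.1) is $U_r(w^r,\beta)=U_s(w^r,\beta)$, which is a word in the $z_{pq}$ with $p,q\neq r$. So it commutes with $z_r(\beta')$ if $\beta'w=0$, and with $z^r(w')$ if $\beta w'=0$. Expanding commutators, we get
$$U_r(w,\beta'+\beta)=U_r(w,\beta')U_r(w,\beta),\qquad U_r(w+w',\beta)=U_r(w,\beta)U_r(w',\beta).$$
In the first formula, $\beta'$ need only satisfy $\beta'_r=0$ and $\beta'w=0$.

For $b\in t\tau^4M$, define
$$Y(v,b)=U_r(w,\beta),\qquad w=tv-v_m\sigma,\qquad\beta=(t\tau^2)^{-1}b|_{V_m},$$
where $r\neq m$ is any zero of $b$. It lifts $T(w,b/t)$, and hence $T(v,b)$. The formulas above give (Y1)–(Y3), and Proposition 4.5 gives (Y5).

For (Y4), write $Y(v,c)=U_s(w^s,\gamma)\,z_s(\tau^2w_s\gamma)$, where $\gamma$ is the row attached to $c$. By (Y1) and (Y3), conjugation by the second factor takes $Y(e_r,b)$ to $Y(e_r+\tau^2w_s\gamma_re_s,b)$. The first factor is a word that avoids the index $s$. So it acts on the formula for $U_s$ through its matrix, and this matrix fixes $b$. Altogether,
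$${}^{Y(v,c)}Y(e_r,b)=Y(e_r+\tau^2\gamma_rw,b)=Y(v,c_rb)\,Y(e_r,b).\qquad∎$$

Let $\varphi\in M_2$ be $m$-deep. By (2.1), $\varphi=\sum t^{-1}\varphi_{ij}k_{mij}$, where the sum is over $i<j$ different from $m$. Define
$$X_m(v,\varphi)=\prod_{i<j}Y_m(v,t^{-1}\varphi_{ij}\,\iota_vk_{mij}).$$
This lifts $T(v,\iota_v\varphi)$. As $n\geq6$, any two factors have a common zero other than $m$. So by (Y2), $X_m$ is additive in $\varphi$, and
$$X_m(v,\varphi)=Y_m(v,\iota_v\varphi)\quad\text{if }\varphi\text{ involves at most three indices besides }m.\tag{5.3}$$
By (Y1),
$$X_m(av+a'\sigma,\varphi)=X_m(v,a^2\varphi).\tag{5.4}$$
By (2.1), an $m$-deep $\chi\in M_3$ is a sum of deep multiples of the $k_{mijl}$. Applying (5.3) to each term gives
$$X_m(v,\iota_v\chi)=1.\tag{5.5}$$

### 5.2 Gluing the charts

**Lemma 5.2.** *Eventually $X_m(v,\varphi)=X_{m'}(v,\varphi)$ for all $v$ and all $\varphi$ that are both $m$-deep and $m'$-deep.*

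*Proof.* All coefficients below are divisible by a high power of $\delta=\sigma_m\sigma_{m'}$. Call $(v,b)$ *matched* if $Y_m(v,b)=Y_{m'}(v,b)$.

First consider $(e_p,ak_{mq})$ with $p,q,m$ distinct. It is matched if $p\neq m'$ and $a\in B_p$, by (Y3). For $l\notin\{m,m',p,q\}$, (Y4) gives in both charts
$$[Y(e_p,a_1k_{ml}),Y(e_l,a_2k_{mq})]=Y(e_p,\sigma_ma_1a_2k_{mq}).$$
If $p\neq m'$, we split a monomial so that $a_1\in B_p$ and $a_2\in B_l$. This matches the pair for all deep $a$. If $p=m'$, we take for $a_1$ a fixed power of $\delta$, impose the finitely many relations that match $(e_{m'},a_1k_{ml})$, and let $a_2$ vary. So all these pairs are matched.

By additivity and (5.3), it remains to match $(v,b)$ when $b$ is supported on $\{m,i,j\}$. Choose distinct $r,s\notin\{m,m',i,j\}$. Write $\sigma_mv=w+a'e_r+v_m\sigma$ with $w_m=w_r=0$. In both charts,
$$Y(v,\sigma_mb)=Y(w,b)\,Y(e_r,a'b).$$
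The pairs $(e_r,b)$ are matched by (2.1), (Y2) and the previous paragraph. The pairs $(w,ak_{mr})$ are matched by (Y1). Finally, (Y4) with the common zero $s$ gives
$$Y(w,\sigma_mab)=[Y(w,ak_{mr}),Y(e_r,b)]$$
in both charts. So $(w,b)$ is matched once $b$ is deep enough. ∎

**Lemma 5.3.** *Eventually ${}^hX_m(v,\varphi)=X_m(gv,g\varphi)$ for all $v$, all $m$-deep $\varphi$, all $g\in G$ and all lifts $h$ of $g$.*

*Proof.* For $\alpha\in Aut(F_n)$, consider the family
$$X^\alpha(v,\varphi)=\alpha_*X_m(\alpha^{-1}v,\alpha^{-1}\varphi).$$
It is defined when $\varphi$ is divisible by a high power of $\bar y-1$, where $y=\alpha(x_m)$.

If $\alpha$ is as in Proposition 4.5, then eventually $X^\alpha=X_m$. Indeed, by additivity it suffices to check this on multiples of $k_{mij}$. There we use (5.3) and (Y5), with $r\notin\{m,i,j,p,q\}$. These automorphisms generate the stabilizer of $x_m$ in $Aut(F_n)$ (see [W, §4]). So, up to eventual equality, $X^\alpha$ depends only on $y$, and we denote it by $X_y$.

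By Corollary 4.3(d), $X_{x_{m'}}=X_{m'}$. Transporting Lemma 5.2 by an automorphism now gives:

$(*)$ If $y$ and $z$ belong to a common basis of $F_n$, then eventually $X_y=X_z$ on the multiples of a high power of $(\bar y-1)(\bar z-1)$.

By (2.2), $inn(f)$ takes $(v,\varphi)$ to $(\bar f^{-1}v+a'\sigma,\bar f^2\varphi)$ for some $a'$. By (5.4), this does not change $X_m$. So it suffices to prove the lemma for each Magnus generator $g$; the set of $m$-deep $\varphi$ is $G$-invariant, so inverses and products then follow. That is, we must show that eventually $X_y=X_m$ for $y=g(x_m)$.

This is clear if $y=x_m$. It follows from the invariance under inner automorphisms if $y$ is conjugate to $x_m$. There remains $y=[x_i,x_j]^{-1}x_m$. Choose $l\notin\{m,i,j\}$. Each of $x_l$ and $x_mx_l$ lies in a common basis with $x_m$, and also in one with $y$. By $(*)$, the families $X_y$ and $X_m$ agree on the multiples of a power of $\sigma_m\sigma_l$, and on those of a power of $\sigma_m(x_mx_l-1)$. Both families are additive, and $\sigma_m\in(\sigma_l,x_mx_l-1)$. So they agree on all $m$-deep $\varphi$. ∎

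The transvection $T(v,b)$ fixes $v$ and takes $\varphi$ to
$$\varphi-b\wedge\iota_v\varphi=\varphi+\iota_v(b\wedge\varphi).$$
By Lemma 5.3 and (5.5), $X_{m'}(v,\varphi')$ therefore commutes with $X_m(v,\varphi)$.

Fix $N\geq100$ larger than all the powers required so far. For $\omega=\sum_m\sigma_m^N\omega_m\in I\Lambda^3V^*$, define
$$X(v,\omega)=\prod_mX_m(v,\sigma_m^N\iota_\sigma\omega_m).$$
The sequence $\sigma_1^N,\dots,\sigma_n^N$ is regular, so the $\omega_m$ are unique up to Koszul relations. By Lemma 5.2, $X$ is well defined and additive in $\omega$. Together with Lemma 5.3, **this proves Lemma 3.1(1).**

For $\psi\in I\Lambda^4V^*$ we have
$$X(v,\iota_v\psi)=1,\qquad X(av+v',-\iota_v\psi)=X(v,a\,\iota_{v'}\psi)\,X(v',-\iota_v\psi).\tag{5.6}$$
The first formula follows from (5.5).

In the second, a transvection $T(v,b)$ with $bv'=0$ fixes $v'$ and every form $\iota_v\psi'$. By Lemma 5.3, the two factors on the right therefore commute, in any charts and for any two values of $\psi$. By additivity we may work in one chart $m$, with $\iota_\sigma\psi$ a deep multiple of $k_{mijl}$. There (5.3) reduces the formula to (Y1), with $b=\iota_v\iota_\sigma\iota_{v'}\psi$.

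Next, let $\omega\in\sigma_m^{3N}\Lambda^3V^*$ and $t=\sigma_m$. By (5.4),
$$X(v,\omega)=X_m(t^Nv,t^{-2N}\iota_\sigma\omega).$$
By (5.1), this is a fixed word in elements $z_{pq}(t^{N+1}f(v))$ of chart $m$, where the $f$ are polynomials over $R$ in the coordinates of $v$. By (Y3) and (5.3),
$$z_{pq}(t^{N+1}a)=X(e_p,-t^Na\,\varepsilon_p\wedge\varepsilon_m\wedge\varepsilon_q),$$
and this lies in $W(J)$ when $a\in J$. So modulo $W(J)$, the word depends only on $v$ modulo $J$. **This proves Lemma 3.1(2).**

### 5.3 Completing the proof

Fix $u$. Let $v\in V_u$ be unimodular, and let $\beta\in\sigma_uIV_u^*$ satisfy $\beta v=0$. Choose $\eta\in I\Lambda^2V_u^*$ with $\sigma_u\iota_v\eta=\beta$, and send
$$\{v,\beta\}\mapsto X(v,\varepsilon_u\wedge\eta).$$
The right side lifts $1+v\beta\in P_u$. It does not depend on $\eta$. Indeed, if $\iota_v\eta=0$ and $\ell v=1$, then $\eta=\iota_v(\ell\wedge\eta)$, and (5.6) applies.

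The relations (T1) and (T2) follow from Lemma 3.1(1). For (T3), choose $\ell,\ell'\in V_u^*$ dual to $v,v'$, and apply (5.6) to $\psi=-\sigma_u^{-1}\varepsilon_u\wedge\ell'\wedge\ell\wedge\beta$. We obtain a homomorphism $\mathcal T(R,\sigma_uI)\to H$.

By Proposition 2.3(b), it eventually factors through a homomorphism $\theta_u$ on $E=E_d(R,\sigma_uI)$. By Lemma 3.1(1),
$${}^h\theta_u(A)=\theta_u({}^gA)\quad\text{whenever }h\text{ lifts }g\in P_u.\tag{5.7}$$

Let $\mathcal O\leq\mathbb F_n$ be generated by the Magnus generators that fix $x_u$. Let $\mathcal O_1$ be its free factor on the generators in which $u$ does not occur. Write $\mathcal O=\mathcal O_0\rtimes\mathcal O_1$, where $\mathcal O_0$ is the normal closure of the remaining generators. The image $\bar\kappa\in G$ of any $\kappa\in\mathcal O_0$ lies in $GL_d(R,\sigma_u)$.

Put $\mathcal N=\{\kappa\in\mathcal O_0:\bar\kappa\in E\}$. By Proposition 2.3(a), $\mathcal O/\mathcal N$ is polycyclic-by-$\mathcal O_1$, and so finitely presented. Hence $\mathcal N$ is finitely normally generated in $\mathcal O$. By (5.7), finitely many relations ensure that
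$$\kappa=\theta_u(\bar\kappa)\ \text{ in }H\quad\text{for all }\kappa\in\mathcal N.\tag{5.8}$$

We impose two further conditions. The word $\prod_pC_{pu}\in\mathcal O_0$, which represents $inn(x_u)^{-1}$, is to be trivial in $H$. Also, using Proposition 4.2, we lift $\Phi^{(u)}\rtimes\mathcal O_1$ to $H$, in such a way that the image $\tilde\Phi$ of $\Phi^{(u)}$ lies in the image of $\mathcal O_1$.

Using the same letters for images in $H$, define
$$\tilde Q_u=\theta_u(E)\cdot\mathcal O_0\cdot\tilde\Phi.$$
This is a subgroup normalized by $\mathcal O$, and it maps into the image of $Q_u$. **This proves Lemma 3.1(4).**

The map $\tilde Q_u\to\Omega$ is injective. Suppose that $\theta_u(A)\kappa\tilde\phi$ lies in its kernel. By Lemma 2.1(a), $A\bar\kappa\phi$ is a power of $inn(x_u)$. So $\phi=1$, and after multiplying $\kappa$ by a power of $\prod_pC_{pu}$, we have $A\bar\kappa=1$. By (5.8), the element is trivial.

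It remains to show that $W(\sigma_uR)\subseteq\tilde Q_u$. Work in any chart $m$, with $t=\sigma_m$, and let $a\in t^{24}R$.

For $p\neq u$, Corollary 4.3(a) gives $\xi_p(b)\in\mathcal O$ and $\xi_p(\sigma_ub)=[C_{pu},\xi_p(b)]\in\mathcal O_0$. Expanding $z_{pq}$ through an index $l\neq u$, we conclude that
$$z_{pq}(a)\in\mathcal O,\qquad z_{pq}(\sigma_ua)\in\tilde Q_u\qquad(p\neq u).$$

If $m\neq u$, then by (2.3) we may impose $z_{ul}(\sigma_ut^6)\in\tilde\Phi$ for each $l$. Then also
$$z_{uq}(\sigma_ua)=[z_{ul}(\sigma_ut^6),z_{lq}(t^{-6}a)]\in\tilde Q_u.$$

Finally, for $\omega\in I\Lambda^3V^*$, the element $X(v,\sigma_u\omega)$ is a product of elements $Y_m(v,\sigma_ub)=Y_m(\sigma_uv,b)$. Choose a zero $r\notin\{m,u\}$ of $b$. By (5.1), such an element equals
$$[z^r(\sigma_u\tau w^r),z_r(\tau\beta)]\cdot z_r(\sigma_u\tau^2w_r\beta).$$
Here $z_r(\tau\beta)\in\mathcal O$, and the other two entries lie in $\tilde Q_u$. So the product lies in $\tilde Q_u$. **This proves Lemma 3.1(3)**, and with it Theorem 1.2. ∎

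## 6 Remarks and open problems

The hypothesis $n\geq6$ is used in two ways. It provides the spare indices needed in §§4–5. It also puts $SL_{n-1}(R)$ in the range of Tulenbaev's theorem (K3). The second use looks the harder one to remove.

**Problem 6.1.** Is $IA(\Phi_5)$ finitely presented?

Theorem 1.2 implies that $H_2(IA(\Phi_n),\mathbb Z)$ is finitely generated for $n\geq6$. Our proof does not compute this group, since Propositions 2.3 and 3.3 give only finiteness statements.

**Problem 6.2.** Find an explicit finite presentation of $IA(\Phi_n)$, and compute its Schur multiplier.

Section 4 relies on the generators $C_{pl}$, which do not belong to the commutator subgroup of $IA(\Phi_n)$. So it does not apply directly to smaller subgroups.

**Problem 6.3.** For large $n$, are all terms of the lower central series of $IA(\Phi_n)$ finitely presented?

## 7 Index of notations

- $G$, $\Omega$, $B_p$, $V$, $M_j$, $M^{(p)}$, $k_{ij}$, $T(v,b)$, $G(J)$: §2.1.
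- $C_{pl}$, $L_{pij}$, $\mathbb F_n$, $P_u$, $V_u$, $\Phi^{(u)}$, $Q_u$, $J_u$: §2.1.
- $\mathcal T(A,J)$, $\{v,\beta\}$: §2.2.
- $H$, $\alpha_*$, "lifts", "eventually": §2.3.
- $I$, $I'$, $X(v,\omega)$, $W(J)$, $\tilde Q_u$, $\theta_u$: Lemma 3.1.
- $\xi_p$, $O_p$: §4.1.
- $\xi_{pq}$, $z_{pq}$, $z_r$, $z^r$: §4.2.
- "chart", "deep", "sparse", $Y_m$, $X_m$: §5 and §5.1.
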